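\documentclass[11pt]{article}

\usepackage[letterpaper,left=1.25in,right=1.25in,top=1in,bottom=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[section]

\newcommand{\cl}{\operatorname{cl}}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title{A Nearly Tight $q^t$ Bound for the Density of
  $M(K_t)$-Minor-Free Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Geelen and Whittle proved that a simple matroid with no $U_{2,\ell+2}$-minor
and no $M(K_t)$-minor has at most $\lambda(\ell,t)$ elements per unit of rank.
For fixed $\ell$, Nelson, Norin and Rivera Omana bounded the optimal
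$\lambda(\ell,t)$ by $\exp(O(t^2\log t))$, while the known examples are only
exponential in $t$. We determine it up to a polylogarithmic factor. If $q$ is
the largest prime power not exceeding $\ell$, then
\[
  q^{t-3}\leq\lambda(\ell,t)\leq q^t(\log t)^{C}
\]
for all $t\geq4$, where $C$ depends only on $\ell$. The main step finds, in
every such matroid of density $d$, a minor of rank at most $t-3$ with at least
$d/(\log t)^C$ points. In quadratically dense minor-closed classes we obtain
the bound $t(\log t)^C$, so the Kostochka--Thomason theorem holds in all of
them up to the power of the logarithm.
\end{abstract}

\section{Introduction}

Matroids are finite, and our terminology follows Oxley~\cite{oxley}. We write
$\eps(M)$ for the number of points (rank-one flats) of a matroid $M$. If
$r(M)>0$, the \emph{density} of $M$ is $d(M):=\eps(M)/r(M)$. For an integer
$\ell\geq2$, let $\cU(\ell)$ be the class of matroids with no
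$U_{2,\ell+2}$-minor. It contains every matroid representable over a field with
at most $\ell$ elements. For a minor-closed class $\cM$, let $h_\cM(r)$ be the
largest number of points in a member of rank at most $r$, and let
$\lambda_\cM(t)$ be the supremum of the densities of the members with no
$M(K_t)$-minor. Put $\lambda(\ell,t):=\lambda_{\cU(\ell)}(t)$.

For the class of graphic matroids, $\lambda_\cM(t)=\Theta(t\sqrt{\log t})$ by
the theorem of Kostochka~\cite{kostochka} and Thomason~\cite{thomason}. Geelen
and Whittle~\cite{geelen-whittle}, confirming a conjecture of Kung, showed that
a linear density bound holds far beyond graphs.

\begin{theorem}[Geelen--Whittle~\cite{geelen-whittle}]\label{thm:gw}
For all integers $\ell\geq2$ and $t\geq4$, the quantity $\lambda(\ell,t)$ is
finite.
\end{theorem}

Geelen~\cite{geelen} later gave a doubly exponential bound. The strongest
general estimate known to us is due to Nelson, Norin and Rivera
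Omana~\cite{nno}. We record only its dependence on $t$.

\begin{theorem}[Nelson--Norin--Rivera Omana~\cite{nno}]\label{thm:nno}
For fixed $\ell\geq2$, we have $\lambda(\ell,t)\leq\exp(O(t^2\log t))$.
\end{theorem}

Examples in~\cite{nno} show that $\lambda(\ell,t)$ is at least exponential in
$t$. This leaves open whether the exponent is linear in $t$ and, if so, what
the base is. We answer both questions by proving for matroids an analogue
of the following theorem, which sharpens a result of Delcourt and
Postle~\cite{delcourt-postle}. A related sharp dichotomy for graphs was proved
by Wang and Yang~\cite{wang-yang}.

\begin{theorem}[Lin~\cite{lin}]\label{thm:lin}
There is a constant $C_{1.3}$ such that, whenever $k\geq t\geq3$, a
$K_t$-minor-free graph with at least $C_{1.3}k$ edges per vertex has a
$k$-connected subgraph on at most $C_{1.3}^2t\log t$ vertices.
\end{theorem}

The proofs in~\cite{geelen-whittle,nno} build a highly connected configuration
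one rank at a time, and lose a large factor at every step. Lin instead
contracts for as long as the loss stays small compared with a degree sum, with
no cap on individual degrees. The failure of every further contraction then
exhibits a small dense piece. A matroid has no vertices, so the lemmas
of~\cite{lin} do not apply, but extremal contraction does. We use it three times,
with weights counting triangles, pairs of identified elements, and useful
identifications. These steps produce many triangles on one element, almost
every two of which extend to an $M(K_4)$. The first two steps lose a constant
factor, and the third is repeated only $O(\log\log t)$ times.

The outcome is a counterpart of Theorem~\ref{thm:lin} for matroids.

\begin{theorem}\label{thm:main}
For every integer $\ell\geq2$ there is a constant $C_{1.4}$ with the following
property. If $t\geq4$ and $M\in\cU(\ell)$ has positive rank and no
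$M(K_t)$-minor, then $M$ has a minor $M'$ with
\[
  r(M')\leq t-3
  \qquad\text{and}\qquad
  \eps(M')\geq\frac{d(M)}{(\log t)^{C_{1.4}}}.
\]
\end{theorem}

The density bounds follow from this theorem and its proof.

\begin{theorem}\label{thm:density}
Let $\ell\geq2$, and let $\cM$ be a minor-closed subclass of $\cU(\ell)$. There
is a constant $C_{1.5}$, depending on $\cM$ and on $q$ below, such that the
following hold for all $t\geq4$.
\begin{enumerate}
  \item If $q>1$ and $h_\cM(r)=O(q^r)$, then
    $\lambda_\cM(t)\leq q^t(\log t)^{C_{1.5}}$.
  \item If $h_\cM(r)=O(r^2)$, then $\lambda_\cM(t)\leq t(\log t)^{C_{1.5}}$.
\end{enumerate}
In particular, $\lambda(\ell,t)\leq q^t(\log t)^{C_{1.5}}$, where $q$ is the
largest prime power not exceeding $\ell$.
\end{theorem}

The first bound is tight apart from the logarithms, as the examples
of~\cite{nno} show.

\begin{theorem}[Nelson--Norin--Rivera Omana~\cite{nno}]\label{thm:lower-bound}
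Let $q$ be a prime power and let $t\geq4$. If a minor-closed class $\cM$
contains all $\GF(q)$-representable matroids, then
$\lambda_\cM(t)\geq q^{t-3}$.
\end{theorem}

A short proof of Theorem~\ref{thm:lower-bound} is included in
Section~\ref{sec:lower-bound}. Theorems~\ref{thm:gw}--\ref{thm:lin} are quoted
for comparison and are not used below.

\section{Preliminaries}

Logarithms are natural unless a base is shown. Lines and planes are flats of
rank two and three. A line is \emph{long} if it contains at least three points,
and a \emph{triangle} is a three-element circuit. We keep the elements of $Z$
as loops of $M/Z$, so that contraction does not change the ground set, and we
write $Z+e$ for $Z\cup\{e\}$. A sequence of elements is \emph{independent} if
its entries are distinct and form an independent set. We often use the
following fact: if a set has the same rank in $M$ and in $M/Z$, then these two
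matroids agree on its closure in $M$.

We need Kung's bound and the Growth Rate Theorem.

\begin{theorem}[Kung~\cite{kung}]\label{thm:kung}
Every $M\in\cU(\ell)$ satisfies $\eps(M)\leq(\ell^{r(M)}-1)/(\ell-1)$.
\end{theorem}

Thus, in a member of $\cU(\ell)$, a line has at most $\ell+1$ points and a
plane has at most $2\ell^2$ points. Also, at most $\ell+1$ lines of a plane
pass through a given point.

\begin{theorem}[Geelen--Kung--Whittle~\cite{gkw}]\label{thm:growth}
For every minor-closed class $\cM\subseteq\cU(\ell)$, one of the following
holds:
\begin{enumerate}
  \item $h_\cM(r)=O(r)$;
  \item $\cM$ contains all graphic matroids and $h_\cM(r)=O(r^2)$; or
  \item for some prime power $q$, the class $\cM$ contains all
    $\GF(q)$-representable matroids and $h_\cM(r)=O(q^r)$.
\end{enumerate}
\end{theorem}

The next definitions replace vertices. Fix a nonloop $x$ of $M$. A \emph{page}
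is an ordered pair $v=(a_v,b_v)$ such that $\{x,a_v,b_v\}$ is a triangle. Its
\emph{line} is $\cl(\{x,a_v\})$. The page \emph{survives} in $M/Z$ if $x,a_v$
is independent in $M/Z$, and it is then a page of $M/Z$. Pages $v$ and $w$
\emph{coincide} if $a_v$ is parallel to $a_w$ and $b_v$ is parallel to $b_w$.
They are \emph{adjacent} if their lines are distinct and some nonloop
\[
  c\in\cl(\{a_v,a_w\})\cap\cl(\{b_v,b_w\})
\]
exists. We call $c$ a \emph{label} of the pair. In a graph, a page corresponds
to a common neighbor of the ends of $x$, and a label to an edge between two
such neighbors.

A \emph{book with spine $x$} is a nonempty set $\Omega$ of pages with pairwise
distinct lines. The elements $a_v$, for $v\in\Omega$, represent distinct points
of $M/x$, and their rank in $M/x$ is the \emph{rank} of $\Omega$. The book has
\emph{defect at most $\xi$} if each page is nonadjacent to at most
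$\xi|\Omega|$ other pages of $\Omega$.

\begin{lemma}\label{lem:pages}
Let $v$ and $w$ be adjacent pages with label $c$.
\begin{enumerate}
  \item The sets $\{a_v,a_w,c\}$ and $\{b_v,b_w,c\}$ are triangles, and $c$ is
    unique up to parallel elements. In $M/c$, the pages $v$ and $w$ survive and
    coincide.
  \item If $x,a_v,a_w$ is independent in $M/Z$, then $v$ and $w$ are adjacent
    in $M/Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Neither of the lines $\cl(\{a_v,a_w\})$ and $\cl(\{b_v,b_w\})$ contains $x$.
They therefore meet the line of $v$ only in the points of $a_v$ and $b_v$,
respectively, and these points differ. So the two lines are distinct, and $c$
is not on the line of $v$. Likewise $c$ is not on the line of $w$. This gives
the first assertion. For the second, $M$ and $M/Z$ agree on the plane
$\cl(\{x,a_v,a_w\})$.
\end{proof}

The following is the usual argument behind Desargues' theorem.

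\begin{lemma}\label{lem:clique}
Let $t\geq4$, and let $(a_1,b_1),\ldots,(a_{t-2},b_{t-2})$ be pairwise adjacent
pages such that $x,a_1,\ldots,a_{t-2}$ is independent. Then $M$ has an
$M(K_t)$-restriction.
\end{lemma}

\begin{proof}
Let $c_{ij}$ be a label of the $i$th and $j$th pages. In the complete graph on
$\{p,p',1,\ldots,t-2\}$, assign $x$ to $pp'$, $a_i$ to $pi$, $b_i$ to $p'i$,
and $c_{ij}$ to $ij$. Triangles of the graph through $p$ or $p'$ are mapped to
triangles of $M$, by Lemma~\ref{lem:pages}. For distinct $i,j,k$, the elements
$c_{ij},c_{jk},c_{ik}$ lie in
\[
  \cl(\{a_i,a_j,a_k\})\cap\cl(\{b_i,b_j,b_k\}),
\]
which has rank at most $3+3-4=2$. No two of them are parallel; for instance,
$\cl(\{a_i,a_j\})$ and $\cl(\{a_j,a_k\})$ meet only in the point of $a_j$. So
they also form a triangle.

By induction on the length of a path, the element assigned to an edge is
spanned by the image of any path joining its ends. Hence the image of every
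spanning tree spans a flat of rank $t-1$ and is independent, while the image of
every cycle is dependent. The assignment is thus an isomorphism from $M(K_t)$
to a restriction of $M$.
\end{proof}

\section{Proof of the main theorem}

Fix $\ell\geq2$. We first find many points, a positive proportion of whose
pairs span long lines. This is a version of Mader's dense neighborhood
argument~\cite{mader}, in which the contraction is extremal for the number of
triangles per point.

\begin{lemma}\label{lem:collinear}
Let $M\in\cU(\ell)$ have density $d\geq8\ell^3$. Then some simple minor of $M$
has a set $P$ of $n\geq d/(4\ell^3)$ elements such that at least
$n^2/(3\ell^3)$ ordered pairs of distinct elements of $P$ span long lines.
\end{lemma}

\begin{proof}
Let $\tau(\cdot)$ denote the number of triangles in the simplification of a
matroid. Choose a simple minor $M_1$ of $M$ with $d(M_1)\geq d$ and with
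positive rank as small as possible. Then $r(M_1)\geq2$, and every element $e$
satisfies
\[
  d<\eps(M_1)-\eps(M_1/e)=1+\sum_{L\ni e}(|L|-2)
  \leq1+\sum_{L\ni e}\binom{|L|-1}{2},
\]
where $L$ ranges over lines. So every element is in more than $d-1$ triangles,
and $\tau(M_1)\geq d\,\eps(M_1)/4$.

Now let $M_2$ be a simple minor of $M$ of positive rank maximizing
$D:=\tau(M_2)/\eps(M_2)$. Then $D\geq d/4\geq2\ell^3$. Choose an element $e$ in
at most $3D$ triangles of $M_2$. Let $P$ be the set of points of $M_2/e$ that
arise from long lines through $e$, and put $n:=|P|\leq3D$. Let $m$ count the
unordered pairs in $P$ that span long lines of $M_2/e$. Since
$\tau(M_2/e)\leq D\,\eps(M_2/e)$,
\begin{equation}\label{eq:loss}
  \tau(M_2)-\tau(M_2/e)\geq D\bigl(\eps(M_2)-\eps(M_2/e)\bigr)\geq D(n+1).
\end{equation}

At most $\binom{\ell+1}{3}n\leq\ell^3n$ triangles of $M_2$ span $e$. Every
other triangle projects to a collinear triple of points of $M_2/e$, and is
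determined by that triple together with the preimages of any two of its
points. A point has at most $\ell$ preimages, and only one if it is outside
$P$. Therefore a triple has at most $\ell^2$ preimages, and has at most one
unless two of its points lie in $P$. At most $(\ell-1)m$ collinear triples have
two points in $P$. With~\eqref{eq:loss}, this gives
\[
  D(n+1)\leq\ell^3n+\ell^3m.
\]
It follows that $n\geq1$ and $2m\geq Dn/\ell^3\geq n^2/(3\ell^3)$. Since
$2m\leq n^2$, we also have $n\geq D/\ell^3\geq d/(4\ell^3)$. The simplification
of $M_2/e$ is the required minor.
\end{proof}

Next we turn collinear pairs into adjacent pages. The pigeonhole step in
Claim~\ref{clm:many-links} is of the kind used for frame matroids
in~\cite{nno}, and the selection of a neighborhood at the end is an instance of
dependent random choice~\cite{fox-sudakov}.

\begin{lemma}\label{lem:book}
For all $\delta,\xi\in(0,1]$ there are $\alpha>0$ and $n_0$, depending also on
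$\ell$, such that the following holds. Let $M\in\cU(\ell)$ be simple, and let
$P$ be a set of $n\geq n_0$ elements in which at least $\delta n^2$ ordered
pairs of distinct elements span long lines. Then some contraction of $M$
contains a book with at least $\alpha n$ pages and defect at most $\xi$.
\end{lemma}

\begin{proof}
Put
\[
  \beta:=\frac{\delta^{2\ell}}{\ell^2},\qquad
  \kappa:=\frac{\xi}{24},\qquad
  \gamma:=\frac{\kappa\beta^2}{48},\qquad
  \eta:=\frac{\gamma^2}{2\ell^3},\qquad
  \Lambda:=2\ell\exp(1/\eta),
\]
and let $n$ be large in terms of these numbers. Let $G$ be the graph on $P$
whose edges are the pairs spanning long lines. For each edge $uv$, fix a third
element $\langle uv\rangle$ on its line. Given $x\in P$, we identify each
$v\in N_G(x)$ with the page $(v,b_v)$, where $b_v:=\langle xv\rangle$. The word
\emph{adjacent} will always refer to pages, and not to $G$.

Let $M'$ be a contraction of $M$, and let $v,w\in N_G(x)$. Call $z\in P$ a
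\emph{link} for $(v,w)$ in $M'$ if $x,v,z,w$ is independent in $M'$ and there
are elements $c,c'$ such that $\{v,z,c\}$ and $\{z,w,c'\}$ are triangles of
$M'$ and $b_v$ is parallel to $b_w$ in $M'/\{c,c'\}$.

\begin{claim}\label{clm:links}
If $z$ is a link for $(v,w)$ in $M'$, witnessed by $c,c'$, then $v$ and $w$ are
adjacent in $M'/c$. Also, if $z\in N_G(x)$ is adjacent in $M'$ to both $v$ and
$w$, and $x,v,z,w$ is independent in $M'$, then $z$ is a link for $(v,w)$.
\end{claim}

\begin{proof}
In the first case, $x,v,w$ is independent in $M'/c$, and $c'$ is a nonloop of
$M'/c$ on the line through $v$ and $w$. The elements $b_v,b_w$ are independent
in $M'/c$ and become parallel on contracting $c'$, so they span $c'$ in $M'/c$.
Thus $c'$ is a label.

In the second case, let $c$ and $c'$ be labels of $(v,z)$ and $(z,w)$. Both
$x,v,c,c'$ and $x,w,c,c'$ are independent, so $b_v$ and $b_w$ are nonloops of
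$M'/\{c,c'\}$. By Lemma~\ref{lem:pages}, $b_w$ is spanned by $\{b_v,c,c'\}$,
and $c,c'$ witness that $z$ is a link.
\end{proof}

\begin{claim}\label{clm:many-links}
For some $x\in P$, there are at least $\beta n^3$ triples $(v,z,w)$ such that
$z$ is a link for $(v,w)$ in $M$.
\end{claim}

\begin{proof}
By convexity, at least $\delta^{2\ell}n^{\ell+2}$ sequences
$x,z,v_1,\ldots,v_\ell$ have $v_i\in N_G(x)\cap N_G(z)$ for all $i$. In a
dependent sequence some entry is spanned by the earlier ones, so
Theorem~\ref{thm:kung} shows that at most $(\ell+2)\ell^{\ell+1}n^{\ell+1}$
sequences are dependent. Hence at least $\delta^{2\ell}n^{\ell+2}/2$ are
independent.

Take an independent one, and put $c_i:=\langle v_iz\rangle$ and
$Y:=\{c_1,\ldots,c_\ell\}$. Then $x,z,c_1,\ldots,c_\ell$ is independent. In
$M/Y$, each $v_i$ is parallel to $z$ and $\{x,v_i,b_{v_i}\}$ is still a
triangle. The line through $x$ and $z$ has at most $\ell-1$ further points, so
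$b_{v_i}$ and $b_{v_j}$ are parallel in $M/Y$ for some $i<j$. Contracting
$Y\setminus\{c_i,c_j\}$ does not lower the rank of
$\cl(\{x,z,c_i,c_j\})$, so they are already parallel in $M/\{c_i,c_j\}$. Thus
$z$ is a link for $(v_i,v_j)$.

A quadruple $(x,v,z,w)$ arises in this way from at most
$\binom{\ell}{2}n^{\ell-2}$ sequences. There are therefore at least
$\beta n^4$ such quadruples, and we average over $x$.
\end{proof}

Fix this $x$. For $Z\subseteq E(M)$ with $x\notin\cl(Z)$, call
$(u,u')\in P^2$ \emph{degenerate} in $M/Z$ if $\{x,u,u'\}$ has rank at most two
there. Let $I(Z)$ be the number of degenerate pairs. Let $R(Z)$ be the set of
pairs in $N_G(x)^2$ that are degenerate or adjacent in $M/Z$. By
Lemma~\ref{lem:pages}, $R(Z)$ increases with $Z$. Choose $Z$ to maximize
\[
  |R(Z)|-\eta n^2\log I(Z),
\]
and put $M':=M/Z$ and $I:=I(Z)$. Since $I(\varnothing)\leq(\ell+2)n\leq2\ell n$,
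comparison with the empty set gives $I\leq\Lambda n$.

Let $\cE$ contain one element from each point of $M'$ other than that of $x$. A
nondegenerate pair $(u,u')$ becomes degenerate in $M'/e$ only when $e$ is in
the plane spanned by $x,u,u'$. This happens for at most $2\ell^2$ elements
$e\in\cE$. By the choice of $Z$ and the inequality $\log(1+y)\leq y$,
\begin{equation}\label{eq:gain}
  \sum_{e\in\cE}|R(Z+e)\setminus R(Z)|
  \leq\frac{\eta n^2}{I}\sum_{e\in\cE}\bigl(I(Z+e)-I\bigr)
  \leq\frac{2\eta\ell^2n^4}{I}.
\end{equation}

\begin{claim}\label{clm:closure}
In $M'$, at most $4\gamma n^3$ triples $(v,z,w)\in P^3$ make $x,v,z,w$
dependent. Moreover, there are at most $2\gamma n^3$ triples $(v,z,w)$ such
that $z$ is a link for $(v,w)$ but $v$ and $w$ are not adjacent.
\end{claim}

\begin{proof}
Call $u\in P$ \emph{light} if $(u,u')$ is degenerate for at most
$I/(\gamma n)$ elements $u'\in P$. At most $\gamma n$ elements are not light.
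Since $I/(\gamma n)\leq\Lambda/\gamma<n$, no light element is spanned by $x$.
Each line through $x$, and hence each parallel class, contains at most
$I/(\gamma n)$ light elements.

At most $3\gamma n^3$ triples have an entry that is not light. In any other
dependent triple, some entry lies in the flat spanned by $x$ and the earlier
entries. This flat has rank at most three, so it contains at most
$(\ell+1)\Lambda/\gamma$ light elements. There are thus at most
$3(\ell+1)\Lambda n^2/\gamma\leq\gamma n^3$ such triples, which proves the
first assertion.

For the second, at most $\gamma n^3$ triples have $z$ not light. Suppose that
$z$ is a light link for a nonadjacent pair $(v,w)$. Then $(v,w)\notin R(Z)$,
and Claim~\ref{clm:links} gives $e\in\cE$ such that $\{v,z,e\}$ is a triangle
and $(v,w)\in R(Z+e)$. Given $v,w,e$, the element $z$ lies in one of at most
$\ell$ parallel classes, so there are at most $\ell I/(\gamma n)$ choices for
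it. By~\eqref{eq:gain}, the number of these triples is at most
\[
  \frac{\ell I}{\gamma n}\cdot\frac{2\eta\ell^2n^4}{I}=\gamma n^3.
  \qedhere
\]
\end{proof}

Let $\Gamma$ be the graph on $N_G(x)$ given by adjacency in $M'$. A link $z$
for $(v,w)$ in $M$ remains a link in $M'$ if $x,v,z,w$ remains independent. By
Claims~\ref{clm:many-links} and~\ref{clm:closure}, $\Gamma$ has at least
$(\beta-6\gamma)n^2\geq\beta n^2/2$ ordered adjacent pairs. Hence
$\sum_z\deg_\Gamma(z)^2\geq\beta^2n^3/4$. Let $f(z)$ count the ordered
nonadjacent pairs in $N_\Gamma(z)^2$, including the diagonal.
Claims~\ref{clm:links} and~\ref{clm:closure} give
$\sum_zf(z)\leq6\gamma n^3$. Consequently, some $z$ satisfies
\[
  \deg_\Gamma(z)^2-\frac{f(z)}{\kappa}\geq\frac{\beta^2n^2}{8}.
\]
The set $W:=N_\Gamma(z)$ consists of pages of $M'$. It has
$|W|^2\geq\beta^2n^2/8$ and at most $\kappa|W|^2$ ordered nonadjacent pairs.

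It remains to make the lines distinct. Choose a uniformly random subset $W'$ of
$W$ of size $N:=\lfloor\beta^2n/(128\Lambda)\rfloor$. Among ordered pairs of
distinct members of $W'$, the expected number of nonadjacent pairs is at most
$\kappa N^2$, and the expected number of degenerate pairs is at most
$\Lambda nN^2/|W|^2\leq N/16$. By Markov's inequality, we can choose $W'$ so
that these numbers are at most $3\kappa N^2$ and $3N/16$. Delete the at most
$3N/16$ pages that occur in such a degenerate pair, and the at most $N/4$ pages
that are nonadjacent to more than $12\kappa N$ others. What is left is a book
with at least $N/2$ pages and defect at most $24\kappa=\xi$. We may take
$\alpha:=\beta^2/(512\Lambda)$.
\end{proof}

The third step squares the defect at the cost of a constant factor. Put
\[
  \theta:=\frac{1}{80\ell^4}.
\]

\begin{lemma}\label{lem:square}
Let $0<\xi\leq1/8$, and let $M\in\cU(\ell)$ contain a book $\Omega$ with
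$N\geq8$ pages and defect at most $\xi$. Then some contraction of $M$ contains
a book with at least $\theta N$ pages and defect at most $4\xi^2/\theta$.
\end{lemma}

\begin{proof}
Let $x$ be the spine. For $v\in\Omega$, let $U(v)$ be the set of other pages of
$\Omega$ that are nonadjacent to $v$. Then
\[
  \sum_{(v,w)\in\Omega^2}|U(v)\cap U(w)|=\sum_{u\in\Omega}|U(u)|^2\leq\xi^2N^3.
\]
Let $F$ be the set of ordered adjacent pairs $(v,w)$ with
$|U(v)\cap U(w)|\leq4\xi^2N$. At most $N^2/4$ ordered pairs violate this
inequality, and at most $N(\xi N+1)\leq N^2/4$ are nonadjacent or equal. Thus
$|F|\geq N^2/2$.

For $Z$ with $x\notin\cl(Z)$, partition the pages of $\Omega$ that survive in
$M/Z$ into \emph{bundles} according to their lines in $M/Z$. A bundle is
\emph{good} if it contains a pair from $F$ whose pages coincide in $M/Z$. Let
$g(Z)$ count the good bundles, and let $s(Z)$ count the bundles of size one.
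Choose $Z$ to maximize
\[
  \Phi(Z):=g(Z)+8\theta s(Z).
\]

\begin{claim}\label{clm:good-bundles}
$g(Z)\geq\theta N$.
\end{claim}

\begin{proof}
Suppose not. Since $\Phi(Z)\geq\Phi(\varnothing)=8\theta N$, we have
$s(Z)>7N/8$. Hence at least $N^2/4$ pairs in $F$ have both pages in bundles of
size one. By Lemma~\ref{lem:pages}, these pairs are adjacent in $M/Z$. Let
$\cE$ contain one element from each point of $M/Z$ other than that of $x$, and
let $p(e)$ count those pairs that have label $e\in\cE$. Then
$\sum_ep(e)\geq N^2/4$.

Say that $e$ \emph{disturbs} a bundle if, in $M/Z$, it lies on the line of that
bundle or in the plane spanned by this line and the line of another bundle.
Each bundle is disturbed by at most $2\ell^2N$ elements of $\cE$. A bundle that
is not disturbed by $e$ is also a bundle for $Z+e$, and it stays good if it was
good. Every bundle for $Z+e$ is a union of at most $\ell$ bundles for $Z$. The
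pairs counted by $p(e)$ survive and coincide in $M/(Z+e)$, so they lie in at
least $p(e)/\ell^2$ good bundles for $Z+e$. None of these is an undisturbed
bundle. Summing over $e$ yields
\[
  \sum_{e\in\cE}\bigl(\Phi(Z+e)-\Phi(Z)\bigr)
  \geq\frac{N^2}{4\ell^2}-2\ell^2N\,\Phi(Z)
  \geq\left(\frac{1}{4\ell^2}-18\ell^2\theta\right)N^2>0,
\]
contrary to the choice of $Z$.
\end{proof}

From each good bundle choose a pair $(v,w)\in F$ that coincides in $M/Z$, and
keep the page $v$. The chosen pages form a book $\Omega'$ in $M/Z$ with
$|\Omega'|\geq\theta N$. Let $v'$ be the page kept from a different bundle. If
$v'$ is adjacent in $M$ to $v$ or to $w$, then it is adjacent to $v$ in $M/Z$,
by Lemma~\ref{lem:pages}. So $v$ is nonadjacent to at most
$|U(v)\cap U(w)|\leq4\xi^2N\leq(4\xi^2/\theta)|\Omega'|$ other pages of
$\Omega'$.
\end{proof}

We now combine the three steps.

\begin{lemma}\label{lem:final-book}
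There is a constant $C_{3.4}$, depending only on $\ell$, such that the
following holds. Let $t\geq4$, and let $M\in\cU(\ell)$ have no $M(K_t)$-minor
and density $d\geq(\log t)^{C_{3.4}}$. Then some minor of $M$ contains a book
$\Omega$ of defect at most $1/(4t)$ with
\[
  N:=|\Omega|\geq\frac{8d}{(\log t)^{C_{3.4}}},
\]
and some subset of $\Omega$ with at least $3N/4$ pages has rank at most $t-3$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:collinear}, and then Lemma~\ref{lem:book} with
$\delta=1/(3\ell^3)$ and $\xi=\theta/8$. This gives $\alpha_0>0$ and $d_0$,
depending only on $\ell$, such that if $d\geq d_0$, then a minor of $M$
contains a book with at least $\alpha_0d$ pages and defect at most $\theta/8$.

Put $k:=\lceil\log_2\log_2t\rceil$. We have
$\theta^{-k}\leq(2\log_2t)^{\log_2(1/\theta)}$ and $\log t\geq\log4>1$. So we
can choose $C_{3.4}$, independently of $t$, with
\[
  (\log t)^{C_{3.4}}\geq\max\{d_0,\;8\theta^{-k}/\alpha_0\}.
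\]
In particular, $\theta^k\alpha_0d\geq8$. The numbers
$\xi_j:=(\theta/4)2^{-2^j}$ satisfy $\xi_0=\theta/8$ and
$\xi_{j+1}=4\xi_j^2/\theta$. Applying Lemma~\ref{lem:square} $k$ times, we
obtain a book $\Omega$ with
$N\geq\theta^k\alpha_0d\geq8d/(\log t)^{C_{3.4}}$ pages and defect at most
$\xi_k\leq1/(4t)$.

Let $x$ be its spine. Take a maximal sequence $v_1,\ldots,v_s$ of pairwise
adjacent pages of $\Omega$ with $x,a_{v_1},\ldots,a_{v_s}$ independent. By
Lemma~\ref{lem:clique}, $s\leq t-3$. All but at most $sN/(4t)\leq N/4$ pages
are equal or adjacent to each $v_i$. By maximality, their lines lie in
$\cl(\{x,a_{v_1},\ldots,a_{v_s}\})$, so they form a book of rank at most
$t-3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $C_{1.4}:=C_{3.4}$. If $d(M)<(\log t)^{C_{1.4}}$, a single point is a
suitable minor. Otherwise apply Lemma~\ref{lem:final-book}, contract the spine,
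and restrict to the elements $a_v$ of the $3N/4$ or more pages given there.
\end{proof}

The proof of the second part of Theorem~\ref{thm:density} uses a doubling
argument familiar from the study of two-query locally decodable codes;
see~\cite{dvir-shpilka}.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Theorem~\ref{thm:main} gives
$\lambda_\cM(t)\leq(\log t)^{C_{1.4}}h_\cM(t-3)$. Constant factors can be
absorbed into the power of $\log t$, so the first part follows. The class
$\cU(\ell)$ contains all $\GF(q)$-representable matroids exactly when
$q\leq\ell$. Hence Theorem~\ref{thm:growth} gives $h_{\cU(\ell)}(r)=O(q^r)$
for the largest prime power $q\leq\ell$, which proves the last assertion.

For the second part, choose $A\geq1$ with $h_\cM(r)\leq Ar^2$ for all $r\geq1$.
Let $M\in\cM$ have no $M(K_t)$-minor. We may assume that
$d(M)\geq(\log t)^{C_{3.4}}$. Take $\Omega$ and $N$ from
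Lemma~\ref{lem:final-book}. It suffices to prove that $N=O(t\log t)$.

Among the nonempty subsets of $\Omega$ of rank at most $t-3$, choose $\Omega'$
with the largest ratio $\sigma$ of size to rank. Write $n$ for its size and $r$
for its rank. Then $\sigma=n/r\geq3N/(4t)$ and $n\leq At^2$. If $r=1$, then
$\sigma=1$ and we are done, so assume that $r\geq2$. Each page of $\Omega'$ is
nonadjacent to at most $N/(4t)\leq\sigma/3\leq n/6$ others. The labels of pairs
in $\Omega'$ lie in a flat of rank $r+1$. Counting parallel labels as equal,
there are at most $L:=3Ar^2$ of them.

We select labels one at a time. Let $G_j$ be the graph on $\Omega'$ formed by
the adjacent pairs having one of the first $j$ selected labels. A component of
$G_j$ has rank at most $j+1$. As long as $j+1\leq r/2$, it therefore has at
most $\sigma(j+1)\leq n/2$ pages. Each page is then adjacent to at least $n/3$
pages outside its component, so some label occurs on at least $n^2/(6L)$
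unordered pairs joining different components. Select that label next.

For each of these pairs, the component of at least one of its two pages doubles
or more in size. A page $v$ is in at most $\ell$ pairs with a given label $c$,
since the elements $a_w$ of its partners lie in distinct points of
$\cl(\{a_v,c\})$. Thus, in each of $\lfloor r/2\rfloor\geq r/3$ steps, at least
$n^2/(6\ell L)$ pages see their component double. This happens to any one page
at most $\log_2n$ times. Hence
\[
  \frac r3\cdot\frac{n^2}{6\ell L}\leq n\log_2n,
\]
which gives $\sigma\leq54A\ell\log_2(At^2)$. Finally,
$N\leq4t\sigma/3=O(t\log t)$.
\end{proof}

\section{A nearly matching lower bound}\label{sec:lower-bound}

The matroids in this section are the crowns of~\cite{nno}.

\begin{proof}[Proof of Theorem~\ref{thm:lower-bound}]
Work in the $\GF(q)$-vector space
$W\oplus\langle u_1\rangle\oplus\cdots\oplus\langle u_n\rangle$, where
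$\dim W=t-3$. Let $M_n$ be represented by one nonzero vector from each
one-dimensional subspace contained in some $W+\langle u_i\rangle$. Then
\[
  d(M_n)=\frac{nq^{t-3}+(q^{t-3}-1)/(q-1)}{n+t-3}\longrightarrow q^{t-3}
  \qquad(n\to\infty).
\]

This representation has the following property: modulo some subspace of
dimension at most $t-3$, all the vectors lie in a union of linearly independent
one-dimensional subspaces. Deletion preserves the property. So does
contraction, which either leaves the quotient configuration unchanged or
collapses one of these one-dimensional subspaces.

Suppose that $M_n$ has an $M(K_t)$-minor, and consider the inherited
representation. Color each edge of $K_t$ whose image in the quotient is nonzero
by the one-dimensional subspace containing that image. Since $M(K_t)$ has rank
$t-1$, at least two colors occur. The vectors of a triangle satisfy a linear
relation with three nonzero coefficients, so no color occurs exactly once on a
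triangle. In particular, no triangle carries two different colors.

Let $uv$ have the first color. For every other vertex $w$, the triangle $uvw$
has a second edge of that color. Every vertex is therefore incident with an
edge of the first color. Any edge of the second color now shares an end with an
edge of the first, and these two edges lie in a triangle. This contradiction
completes the proof.
\end{proof}

Together with Theorems~\ref{thm:density} and~\ref{thm:growth}, this determines
$\lambda_\cM(t)$ up to a polylogarithmic factor for every minor-closed class
$\cM\subseteq\cU(\ell)$. It is bounded in the linear case. In the quadratic
case it lies between $\Omega(t\sqrt{\log t})$, by the graphic examples
of~\cite{kostochka}, and $t(\log t)^{O(1)}$. In the exponential case it lies
between $q^{t-3}$ and $q^t(\log t)^{O(1)}$. Some logarithmic factor is thus
necessary in the quadratic case. We have not decided whether it can be removed
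in the exponential case.

\section{Acknowledgments}

The goal of contracting in order to reach
a small dense piece was suggested by the work of Lin~\cite{lin}, who builds on Delcourt and
Postle~\cite{delcourt-postle}.

\medskip
\noindent\textbf{Statement of AI Use.}
The proofs and the text were produced by an AI system and have not been
independently refereed.

\end{document}
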